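\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\title{A Derived McKay Correspondence without Crepant Resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\DeclareMathOperator{\homm}{Hom}
\DeclareMathOperator{\ext}{Ext}
\DeclareMathOperator{\gl}{GL}
\DeclareMathOperator{\gsl}{SL}
\DeclareMathOperator{\pgl}{PGL}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\divr}{div}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Dqc}{D_{\mathrm{qc}}}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{exmpl}[defn]{Example}
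\theoremstyle{plain}
\newtheorem{theorem}[defn]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{prps}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\newtheorem{lemma}[defn]{Lemma}
\numberwithin{equation}{section}
\begin{document}
\maketitle

\begin{abstract}
Let $G\subset\gsl_n(\CC)$ be the preimage of an arbitrary finite subgroup of $\pgl_n(\CC)$. We show that the stack $[\CC^n/G]$ has a smooth compactification which is $K$-equivalent and derived equivalent to a smooth projective $n$-fold. In particular, the McKay quiver of $G$ is realised by compactly supported objects on a smooth Calabi--Yau $n$-fold birational to $\CC^n/G$. No crepant resolution of $\CC^n/G$ is assumed to exist.

The same holds for every finite subgroup of $\gsl_n(\CC)$ which preserves a line, and so for every finite linear group once one coordinate is added.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}

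Take a finite subgroup $G$ of $\gsl_n(\CC)$, with $n\geq 2$, and put $X=\CC^n/G$. We construct smooth $n$-folds $Y$ which are in derived McKay correspondence with $G$, whether or not $X$ has a crepant resolution. To do so we first enlarge the quotient stack to a proper orbifold $\cW$:
\[
Y\ \dashrightarrow\ \cW\ \supset\ [\CC^n/G]\ \longrightarrow\ X .
\]

In its usual form, conjectured by Reid \cite{Rei97}, the correspondence is an equivalence $D(Y)\simeq D^G(\CC^n)$ of bounded derived categories, where $Y\to X$ is a crepant resolution. It was established for $n\leq 3$ and $Y$ the $G$-Hilbert scheme in \cite{BKR01}, for symplectic resolutions in \cite{BK04}, and for abelian $G$ and projective $Y$ in \cite{Kaw05}. Logvinenko classified the natural families of $G$-constellations on an arbitrary resolution of an abelian quotient \cite{Log08a}, and used them to reach a non-projective example \cite{Log08b}.

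For $n\geq4$, however, a crepant resolution seldom exists, and then the conjecture says nothing. Even a complete intersection quotient can fail to have a projective one \cite{BC26}. For some groups one can compare $D^G(\CC^n)$ with a non-crepant resolution (\cite{Kaw05}, \cite{KPS18}). The derived category of any projective orbifold embeds into that of a smooth projective variety \cite{BLS16}, but the variety has larger dimension and the embedding is not an equivalence.

We start from a different observation. The singularity $\CC^4/\pm1$ is terminal, so it has no crepant resolution. Yet it lies on a fourfold which flops to a smooth variety, and the flop gives a derived equivalence (cf.\ \cite{Kaw02}, \cite{Kaw05}). That example is toric. We show that the same happens for arbitrarily complicated non-abelian groups, under the following condition.

\begin{defn}\label{defn-index}
The group $G$ has \emph{index one} if there is a one-parameter subgroup $\lambda:\Gm\to\gl_n(\CC)$ commuting with $G$, such that $\det\lambda(t)=t^m$ with $m>0$ and $\lambda(\mu_m)\subset G$.
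\end{defn}

This holds if $G$ contains the scalars $\mu_n$, that is, if $G$ is the preimage of a finite subgroup of $\pgl_n(\CC)$. These are the higher-dimensional analogues of the binary polyhedral groups. It also holds if $G$ has a central element of age one, or if the dimensions of the irreducible constituents of $\CC^n$ have no common factor.

The argument has three stages. In Section \ref{section-flops} we single out the crepant birational maps whose graph induces a derived equivalence. We call them derived flops. We show that they can be recognised locally, and that they can be performed inside any proper orbifold which contains their exceptional locus.

In Section \ref{section-canonical} we study the total space $K(\cZ)$ of the canonical bundle of an orbifold $\cZ$. The destackification theorem of Bergh and Rydh simplifies the stabilisers of $\cZ$ by blow-ups and root constructions. None of these steps is crepant, but each becomes a derived flop on passing to $K(\cZ)$ and adding a divisor at infinity. At the end of the process the singularities of $K(\cZ)$ are cones over dilated simplices, and these do have crepant resolutions. Using a canonical bundle to make a wall-crossing crepant is a known device; see \cite{AS20} for the toric case. Its categorical counterpart is Keller's theorem that Calabi--Yau completion is compatible with localisation \cite{Kel11}.

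In Section \ref{section-quotients} we show that, for $G$ of index one, a partial compactification of $[\CC^n/G]$ is one derived flop away from such a total space. Together these steps give the following (Theorem \ref{theorem-main}).

\begin{theorem*}[McKay correspondence for a compactification]
Let $G\subset\gsl_n(\CC)$ be a finite subgroup of index one. There exist a proper orbifold $\cW$, containing $[\CC^n/G]$ as a dense open substack, and a smooth projective variety $Y$, joined to $\cW$ by a chain of derived flops. In particular $Y$ and $\cW$ are $K$-equivalent and
\[
D(Y)\simeq D(\cW).
\]
The form $dx_1\wedge\dots\wedge dx_n$ has no zeros on $Y$. Let $Y^\circ$ be the complement of its poles. Then $D^G(\CC^n)$ is a Verdier quotient of $D(Y^\circ)$, and the finitely supported objects of $D^G(\CC^n)$ embed fully faithfully into the compactly supported objects of $D(Y^\circ)$.
\end{theorem*}

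This does not prove Reid's conjecture. The variety $Y^\circ$ is not in general a resolution of $X$, and the flops involve divisors outside $[\CC^n/G]$. For a group which is not of index one we obtain the result only after adding a coordinate (Corollary \ref{cor-all}).

\section{Derived flops}\label{section-flops}

\subsection{Graphs of birational maps}

We work over $\CC$. An \emph{orbifold} is a smooth separated Deligne--Mumford stack of finite type which contains a scheme as a dense open substack. It is \emph{projective} if its coarse space is. All functors are derived.

We write $\Dqc(\cU)$ for the quasi-coherent derived category, with its usual $\infty$-categorical enhancement. It satisfies smooth descent, flat base change and the projection formula (see \cite{BFN10}). For an orbifold its compact objects are the perfect complexes \cite{HR17}, and these form the bounded coherent derived category $D(\cU)$.

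A birational map $\phi:\cU\dashrightarrow\cU'$ of orbifolds identifies a dense open subscheme $O$ of $\cU$ with one of $\cU'$. Its \emph{graph} $\Gamma$ is the normalisation of $\cU\times\cU'$ in $O$. This is the unique normal stack which is finite over $\cU\times\cU'$ and contains $O$ as a dense open substack. We denote its projections by $\pi$ and $\pi'$.

\begin{defn}\label{defn-flop}
The map $\phi$ is a \emph{derived flop} if:
\begin{enumerate}
\item $\Gamma$ is smooth, and $\pi$ and $\pi'$ are proper;
\item the relative canonical divisors $K_{\Gamma/\cU}$ and $K_{\Gamma/\cU'}$ are equal;
\item $\Phi=\pi'_*\pi^*:\Dqc(\cU)\to\Dqc(\cU')$ is an equivalence.
\end{enumerate}
\end{defn}

A derived flop is allowed to contract or extract divisors. Passing to compact objects, it gives an equivalence $D(\cU)\simeq D(\cU')$, which acts as $\phi$ on the skyscraper sheaves of general points.

\begin{lemma}\label{lemma-local}
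Let $\phi:\cU\dashrightarrow\cU'$ be a birational map of orbifolds.
\begin{enumerate}
\item\label{item-restrict} Suppose $\phi$ is a derived flop, and $U\subset\cU$, $U'\subset\cU'$ are open substacks with $\pi^{-1}U=\pi'^{-1}U'$. Then $U\dashrightarrow U'$ is a derived flop.
\item\label{item-glue} Suppose there are finite open covers $\{U_i\}$ of $\cU$ and $\{U'_i\}$ of $\cU'$ such that $\phi$ restricts to derived flops $U_i\dashrightarrow U'_i$. Then $\phi$ is a derived flop.
\end{enumerate}
Suppose further that $\phi$ is a map over an orbifold $S$. Let $S'\to S$ be a smooth morphism from an affine scheme, and let $\phi_{S'}$ be the base change of $\phi$.
\begin{enumerate}\setcounter{enumi}{2}
\item\label{item-basechange} If $S$ is an affine scheme and $\phi$ is a derived flop, then so is $\phi_{S'}$.
\item\label{item-descent} If $S'\to S$ is surjective and $\phi_{S'}$ is a derived flop, then so is $\phi$.
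\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{item-restrict}) Only the third condition needs proof. Let $j$ and $j'$ be the open embeddings and $\Phi_U$ the restricted transform. Base change gives $\Phi j_*=j'_*\Phi_U$ and $j'^*\Phi=\Phi_Uj^*$. By the first identity $\Phi_U$ is fully faithful, and by the second it is essentially surjective.

(\ref{item-glue}) The graph of $U_i\dashrightarrow U'_i$ is $\pi^{-1}U_i\cap\pi'^{-1}U'_i$. It is proper over $U_i$, and it is dense and open in $\pi^{-1}U_i$, which is separated over $U_i$. So it equals $\pi^{-1}U_i$, and likewise $\pi'^{-1}U'_i$. The first two conditions follow. Moreover $\Phi$ commutes with restriction to the members of the covers and to their intersections. On all of these it is an equivalence, by (\ref{item-restrict}). Zariski descent gives the third condition.

For the last two items, note that $\cU\times_S\cU'$ is finite over $\cU\times\cU'$, so $\Gamma$ is also the normalisation of $\cU\times_S\cU'$ in $O$. Normalisation commutes with smooth base change. Hence the graph of $\phi_{S'}$ is $\Gamma\times_SS'$, and the first two conditions are smooth-local on $S$.

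(\ref{item-basechange}) The category $\Dqc(\cU\times_SS')$ is the category of modules in $\Dqc(\cU)$ over the $\cO(S)$-algebra $\cO(S')$, and similarly for $\cU'$. The equivalence $\Phi$ is $\cO(S)$-linear, and the transform of $\phi_{S'}$ is the functor it induces on modules.

(\ref{item-descent}) As $S$ has finite diagonal, each $S'\times_S\dots\times_SS'$ is affine, and it is smooth over $S'$. By (\ref{item-basechange}) the transform is an equivalence over each of these schemes. It commutes with flat base change, so smooth descent applies.
\end{proof}

\subsection{The linear model}

Let $H$ be a linear algebraic group and $\lambda:\Gm\hookrightarrow H$ a central subgroup of finite index. Let $W$ be a representation on which $H$ acts generically freely. Write $W=W_+\oplus W_0\oplus W_-$ according to the sign of the $\lambda$-weights, and assume that $W_+$ and $W_-$ are non-zero. Put
\begin{align}\label{eqn-model}
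U_\pm=[\{w_\pm\neq0\}/H],\qquad F_\pm=\{w_\mp=0\}\subset U_\pm .
\end{align}
Each $U_\pm$ is a vector bundle over the proper stack $[(W_\pm\setminus0)/H]$, so it is an orbifold. We have $U_+\setminus F_+=U_-\setminus F_-$.

The next result is essentially known (\cite{Kaw05}; see also \cite{VdB04}, \cite{Seg11}). We include the proof, since we need it for non-abelian $H$ and for the specific functor $\pi'_*\pi^*$.

\begin{prps}\label{prps-linear}
If the $\lambda$-weights of $W$ sum to zero, then $U_+\dashrightarrow U_-$ is a derived flop.
\end{prps}

\begin{proof}
Let $\eta$ be the sum of the positive weights. Let $H\times\Gm$ act on $\{w_+\neq0,\ w_-\neq0\}\times\Aff^1$ by
\[
(h,\tau).(w_+,w_0,w_-,e)=(hw_+,\ hw_0,\ h\lambda(\tau)w_-,\ \tau e),
\]
and let $\Gamma$ be the quotient stack. The formulas
\[
\pi_+=(w_+,\ w_0,\ \lambda(e^{-1})w_-),\qquad \pi_-=(\lambda(e)w_+,\ w_0,\ w_-)
\]
are regular at $e=0$. They are equivariant for $(h,\tau)\mapsto h$ and $(h,\tau)\mapsto h\lambda(\tau)$ respectively. They exhibit $\Gamma$ as the stacky weighted blow-up of $U_\pm$ along $F_\pm$, with exceptional divisor $E=\{e=0\}$. In both cases the weights add up to $\eta$. So $\pi_\pm$ is proper and $K_{\Gamma/U_\pm}=(\eta-1)E$. The proper map $\Gamma\to U_+\times U_-$ is representable, because $H\times\Gm\to H\times H$ is injective. It has finite fibres, because $H/\lambda(\Gm)$ is finite. Hence $\Gamma$ is the graph.

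We have $\pi_{\pm*}\cO=\cO$. For $0<i<\eta$ the sheaf $\cO(-i)$ has no cohomology on a weighted projective stack of total weight $\eta$, so $\pi_{\pm*}\cO_E(iE)=0$. Therefore
\begin{align}\label{eqn-push}
\pi_{\pm*}\cO(iE)=\cO\qquad\text{for } 0\leq i<\eta .
\end{align}
Let $M$ be an irreducible representation of $H$, of $\lambda$-weight $j$, and let $M_\pm$ be the associated bundles on $U_\pm$. Then $\pi_+^*M_+=\pi_-^*M_-\otimes\cO(-jE)$. Call $M$ \emph{small} if $-\eta<j\leq0$. For small $M$, \eqref{eqn-push} gives $\Phi(M_+)=M_-$.

The local cohomology of $\cO_W$ along $\{w_\pm=0\}$ is, up to shift,
\[
\sym W_\pm\otimes\det W_\pm\otimes\sym(W_0\oplus W_\mp)^\vee .
\]
All its $\lambda$-weights have absolute value at least $\eta$. For small $M$ and $M'$ the weight of $M^\vee\otimes M'$ has absolute value less than $\eta$. Hence, for either sign,
\[
\ext^*_{U_\pm}(M_\pm,M'_\pm)=(\sym W^\vee\otimes M^\vee\otimes M')^H,
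\]
concentrated in degree $0$. Under these identifications $\Phi$ acts as the identity, as one sees on the dense open substack $U_+\setminus F_+$.

Finally, $U_\pm$ is quasi-affine over $BH$, so the bundles $M_\pm$ generate $\Dqc(U_\pm)$. The Koszul complex of $w_\pm$ is exact on $U_\pm$. Suitably twisted, it resolves a bundle of weight $j$ by bundles of weights in $[j-\eta,j-1]$, and also by bundles of weights in $[j+1,j+\eta]$. So the small representations already generate. Thus $\Phi$ preserves direct sums and carries a set of compact generators fully faithfully onto a set of compact generators. It is therefore an equivalence.
\end{proof}

\subsection{Surgery}

\begin{prps}\label{prps-surgery}
Let $U$ be a dense open substack of a proper orbifold $\cW$. Let $U\dashrightarrow U'$ be a derived flop which restricts to an isomorphism $U\setminus F\simeq U'\setminus F'$, where $F$ and $F'$ are closed and nowhere dense, and $F$ is proper. Glue $\cW\setminus F$ to $U'$ along this isomorphism. The result is a proper orbifold $\cW'$, and $\cW\dashrightarrow\cW'$ is a derived flop.
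\end{prps}

\begin{proof}
Being proper, $F$ is closed in $\cW$. So $\cW'$ is a well-defined smooth Deligne--Mumford stack of finite type. Let $\Gamma$ be the graph of $U\dashrightarrow U'$. As in the proof of Lemma \ref{lemma-local}(\ref{item-glue}), the preimages in $\Gamma$ of $U\setminus F$ and $U'\setminus F'$ coincide and are isomorphic to $U\setminus F$. Glue $\cW\setminus F$ to $\Gamma$ along this substack to obtain $\overline\Gamma$. Properness is local on the target, so $\overline\Gamma$ is proper and surjective over both $\cW$ and $\cW'$. In particular $\overline\Gamma$ is proper.

The composite $\overline\Gamma\to\overline\Gamma\times\overline\Gamma\to\cW'\times\cW'$ is universally closed, and it factors through the surjection $\overline\Gamma\to\cW'$. Hence the diagonal of $\cW'$ is universally closed. The diagonal is also separated, since this can be checked on an open cover of $\cW'$. So $\cW'$ is separated, and it is proper because $\overline\Gamma$ surjects onto it. Now apply Lemma \ref{lemma-local}(\ref{item-glue}) to the covers $\{U,\cW\setminus F\}$ and $\{U',\cW\setminus F\}$.
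\end{proof}

\section{Canonical bundles of orbifolds}\label{section-canonical}

Let $\cZ$ be a connected orbifold of dimension $n-1$, and let $K(\cZ)$ be the total space of $\omega_\cZ$. It carries a tautological $(n-1)$-form $\theta$, and $d\theta$ is a nowhere vanishing $n$-form. A birational map $\cZ'\dashrightarrow\cZ$ induces a birational map $K(\cZ')\dashrightarrow K(\cZ)$ which preserves $\theta$.

\subsection{Stacky blow-ups}

A \emph{stacky blow-up} $f:\cZ'\to\cZ$ is either the blow-up of a smooth connected closed substack $C$ of codimension $c\geq2$, or the root stack of order $r\geq2$ along a smooth connected divisor $C$. We set $r=1$ in the first case and $c=1$ in the second.

\begin{prps}\label{prps-blowup}
Let $f:\cZ'\to\cZ$ be a stacky blow-up of a proper orbifold. There is an orbifold $U_-$, containing $K(\cZ)$ as a dense open substack, such that the natural map $K(\cZ')\dashrightarrow U_-$ is a derived flop. It restricts to an isomorphism between the complements of nowhere dense closed substacks which are proper over $\CC$.
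\end{prps}

\begin{proof}
Let $I$ be the ideal of $C$, with $I^j=\cO_\cZ$ for $j\leq0$. Give the variable $s$ weight $-1$ and put
\[
B=\spec_\cZ\ \bigoplus_{j\in\ZZ}I^{\lceil j/r\rceil}s^{-j}.
\]
Cover $\cZ$ by affine \'etale charts $S'$ on which $\omega_\cZ$ is trivial. Choose them so that each chart either misses $C$ or has a smooth map $z:S'\to\Aff^c$ with $I=(z_1,\dots,z_c)$. On a chart of the second kind put $y_i=z_is^{-r}$. Then $B$ is the pullback along $z$ of
\[
\Aff^{c+1}\to\Aff^c,\qquad (y,s)\mapsto s^ry,
\]
and each $y_i$ has weight $r$. The locus $\{y=0\}$ is defined globally by the elements of positive weight. We have the standard presentations
\[
[\{s\neq0\}/\Gm]=\cZ,\qquad[\{y\neq0\}/\Gm]=\cZ'.
\]
Put $d=rc-1$ and $E=\{s=0\}\subset\cZ'$. Then $d>0$ and $\omega_{\cZ'}=f^*\omega_\cZ\otimes\cO(dE)$.

Let $\Gm$ act on $B\times_\cZ K(\cZ)$, giving the fibre coordinate $p$ of $K(\cZ)$ weight $-d$. Set
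\[
U_+=[\{y\neq0\}/\Gm],\qquad U_-=[\{(s,p)\neq0\}/\Gm].
\]
Since $p$ has the same weight as $s^d$, the stack $U_+$ is the total space of $f^*\omega_\cZ\otimes\cO(dE)$. That is, $U_+=K(\cZ')$. The open substack $\{s\neq0\}$ of $U_-$ is $K(\cZ)$, with fibre coordinate $p/s^d$. The resulting birational map is the natural one. It is an isomorphism away from $\{s=p=0\}\subset U_+$ and $\{y=0\}\subset U_-$. The first of these is $E$ and the second is a $\PP(1,d)$-bundle over $C$, so both are proper.

Over a chart which misses $C$ we have $U_+=U_-$. Over any other chart, $U_\pm$ are the pullbacks along $z$ of the linear model \eqref{eqn-model} with $H=\Gm$ and weights
\[
(\underbrace{r,\dots,r}_{c},\,-1,\,-d).
\]
In particular $U_-$ is an orbifold. These weights sum to zero. So the claim follows from Proposition \ref{prps-linear} and Lemma \ref{lemma-local}(\ref{item-basechange}),(\ref{item-descent}).
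\end{proof}

\subsection{Root stacks}

Let $Z$ be a smooth projective variety and $D=D_1+\dots+D_k$ a simple normal crossing divisor. The \emph{root stack of $(Z,D)$} with orders $N_1,\dots,N_k$ is the fibre product over $Z$ of the root stacks of order $N_i$ along $D_i$.

We shall use two facts about triangulations of a lattice polytope with vertices at lattice points.
\begin{itemize}
\item[(T1)] Every positive integral dilate of a unimodular simplex has a regular unimodular triangulation (\cite{KKMS73}, Chapter III).
\item[(T2)] Any two regular triangulations are joined by a chain of modifications along circuits (\cite{GKZ94}, Chapter 7, Theorems 1.7 and 2.10).
\end{itemize}
A circuit is a minimal affinely dependent set $J=J_+\sqcup J_-$, split according to the signs in its dependence relation. A modification along $J$ is given by some sets $L_1,\dots,L_q$ of vertices, disjoint from $J$. It replaces the maximal simplices $(J\setminus\{v\})\cup L_i$ with $v\in J_+$ by those with $v\in J_-$, and keeps all the other maximal simplices.

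\begin{prps}\label{prps-root}
Let $\cZ$ be the root stack of $(Z,D)$ with all orders equal to $N$. Then $K(\cZ)$ is a dense open substack of a proper orbifold which is obtained from a smooth projective variety $Y$ by a chain of derived flops. The rational form $d\theta$ has no zeros on $Y$.
\end{prps}

\begin{proof}
If $k=0$, take for $Y$ the projective completion of the line bundle $K(Z)$. Assume $k\geq1$. We first construct a toric model, and then twist it over $Z$.

\emph{Step 1: the fans.} Let $e_0,e_1,\dots,e_k$ be the standard basis of $\ZZ^{k+1}$. Let $T$ be the corresponding torus, with coordinates $u,s_1,\dots,s_k$. Put $w_0=e_0$ and $w_i=e_0+Ne_i$ for $i\geq1$. Take the fan of $\PP^1\times\Aff^k$, whose rays are $\pm e_0,e_1,\dots,e_k$, and star subdivide it at $w_1,\dots,w_k$ in this order. The resulting fan $\Sigma_0$ has the maximal cones
\[
\sigma=\langle w_0,\dots,w_k\rangle,\qquad
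\sigma_\infty=\langle-e_0,e_1,\dots,e_k\rangle,
\]
\[
\sigma_j=\langle w_1,\dots,w_j,e_j,\dots,e_k\rangle\qquad(1\leq j\leq k).
\]
The convex hull $\Delta$ of $w_0,\dots,w_k$ is $N$ times a unimodular simplex. Let $\Delta_j$ be its face spanned by $w_1,\dots,w_j$.

A lattice triangulation $\cT$ of $\Delta$ defines a simplicial refinement $\Sigma(\cT)$ of $\Sigma_0$. We subdivide $\sigma$ according to $\cT$ and keep $\sigma_\infty$. We subdivide $\sigma_j$ by joining $e_j,\dots,e_k$ to the simplices of $\cT$ which lie in $\Delta_j$. Let $\cX(\cT)$ be the toric orbifold of this fan, with primitive ray generators \cite{BCS05}. It is proper over $\Aff^k=\spec\CC[s_1,\dots,s_k]$.

Let $\cT_0$ be the trivial triangulation, which is regular. By (T1) choose a regular unimodular triangulation $\cT_1$. The lattice in the linear span of $\Delta_j$ has the basis $w_j,\ e_1-e_j,\dots,e_{j-1}-e_j$. Together with $e_j,\dots,e_k$ these vectors form a basis of $\ZZ^{k+1}$. Hence $\cX(\cT_1)$ is a smooth variety. Take a convex function defining $\cT_1$ and give it the value $0$ on the rays $-e_0,e_1,\dots,e_k$. This gives a support function for $\Sigma(\cT_1)$ which is strictly convex on each cone of $\Sigma_0$. Star subdivisions are projective, so $\cX(\cT_1)$ is projective over $\Aff^k$.

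\emph{Step 2: the toric flops.} Suppose $\cT'$ is a modification of $\cT$ along a circuit $J$. If $J\subset\Delta_j$, the two triangulations induced on $\Delta_j$ also differ by a modification along $J$. Otherwise the face $\Delta_j$ misses a point of $J_+$ and a point of $J_-$, and the induced triangulations agree. So $\Sigma(\cT')$ is obtained from $\Sigma(\cT)$ by replacing the maximal cones $\langle(J\setminus\{v\})\cup L\rangle$ with $v\in J_+$ by those with $v\in J_-$, for certain sets $L$ of rays.

Fix one such $L$. The $k+2$ vectors of $J\cup L$ define a surjection $\Gm^{k+2}\to T$. Let $H$ be its kernel, acting on $W=\Aff^{k+2}$. The weights of the identity component of $H$ are the coefficients of the primitive linear relation on $J$. They sum to zero, because every point of $\Delta$ has $e_0$-coordinate $1$. The open substacks of $\cX(\cT)$ and $\cX(\cT')$ given by the cones inside $\langle J\cup L\rangle$ are exactly the stacks $U_+$ and $U_-$ of \eqref{eqn-model}. By Proposition \ref{prps-linear} and Lemma \ref{lemma-local}(\ref{item-glue}), the map $\cX(\cT)\dashrightarrow\cX(\cT')$ is a derived flop. By (T2), a chain of such flops leads from $\cX(\cT_1)$ to $\cX(\cT_0)$. They are all $T$-equivariant maps over $\Aff^k$.

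\emph{Step 3: twisting.} Let $P\to Z$ be the $T$-torsor of frames of the line bundles $\omega_Z(D),\cO(D_1),\dots,\cO(D_k)$. The canonical sections of the $\cO(D_i)$ give an equivariant map $P\to\Aff^k$. It is smooth because $D$ has simple normal crossings. Put
\[
\cX(\cT)_Z=Z\times_{[\Aff^k/T]}[\cX(\cT)/T].
\]
Its pullback to $P$ is $P\times_{\Aff^k}\cX(\cT)$. So it is an orbifold, and it is proper over $Z$. Cover $P$ by affine open sets and apply Lemma \ref{lemma-local}(\ref{item-basechange}),(\ref{item-descent}). We obtain a chain of derived flops from $Y:=\cX(\cT_1)_Z$ to $\cX(\cT_0)_Z$. A $T$-linearised relatively ample bundle on $\cX(\cT_1)$ descends to $Y$, so $Y$ is a smooth projective variety.

Consider the open substack of $\cX(\cT_0)_Z$ given by the cone $\sigma$. In the Cox coordinates $p,y_1,\dots,y_k$ of $\sigma$ we have $s_i=y_i^N$ and $u=py_1\cdots y_k$. So a point of this substack consists of:
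\begin{itemize}
\item a point of $Z$;
\item an $N$-th root $(M_i,y_i)$ of each $\cO(D_i)$ with its canonical section;
\item a section $p$ of $\omega_Z(D)\otimes M_1^{-1}\otimes\dots\otimes M_k^{-1}$.
\end{itemize}
The first two items are a point of $\cZ$, and the line bundle in the third is $\omega_\cZ$. So the substack is $K(\cZ)$.

Finally, let $\epsilon$ be a local generator of $\omega_Z(D)$. Then $\theta=u\epsilon$, so $d\theta=u\cdot\frac{du}{u}\wedge\epsilon$. The form $\frac{du}{u}\wedge\epsilon$ has a simple pole along each divisor of $Y$ coming from a ray, and no other zeros or poles. So along a divisor coming from a ray with $e_0$-coordinate $b$, the form $d\theta$ has order $b-1$. For every ray of $\Sigma(\cT_1)$ we have $b\leq1$.
\end{proof}

\subsection{Arbitrary orbifolds}

The reduction to root stacks is provided by the following theorem.

\begin{theorem}[Destackification; \cite{Ber17}, \cite{BR19}, see also \cite{BLS16}, \S4]\label{theorem-destack}
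For every connected orbifold $\cZ$ there is a sequence of stacky blow-ups $\cZ_l\to\dots\to\cZ_0=\cZ$ with the following property. The coarse space $Z$ of $\cZ_l$ is smooth, and $\cZ_l$ is a root stack of $(Z,D)$ for a simple normal crossing divisor $D$.
\end{theorem}

\begin{prps}\label{prps-canonical}
Let $\cZ$ be a connected projective orbifold. Then $K(\cZ)$ is a dense open substack of a proper orbifold which is obtained from a smooth projective variety $Y$ by a chain of derived flops. The form $d\theta$ has no zeros on $Y$.
\end{prps}

\begin{proof}
Take the sequence of Theorem \ref{theorem-destack}. A blow-up induces a projective morphism of coarse spaces, and a root construction does not change the coarse space. So $Z$ is projective. Let $N$ be a common multiple of the orders $N_i$. Extend the sequence by taking a root of order $N/N_i$ along the smooth divisor lying over each $D_i$. We may thus assume that all the orders are $N$.

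Proposition \ref{prps-root} gives $Y$ and a proper orbifold $\cW_l\supset K(\cZ_l)$. Suppose that we have reached a proper orbifold $\cW_{i+1}\supset K(\cZ_{i+1})$. Apply Proposition \ref{prps-surgery} to the derived flop of Proposition \ref{prps-blowup}. This gives a derived flop $\cW_{i+1}\dashrightarrow\cW_i$, where $\cW_i$ is a proper orbifold containing $K(\cZ_i)$ as a dense open substack. After $l$ steps we arrive at $\cW_0\supset K(\cZ)$.
\end{proof}

\section{Quotient singularities}\label{section-quotients}

\subsection{Groups of index one}

Write $V=\CC^n$ and $\Omega=dx_1\wedge\dots\wedge dx_n$.

\begin{lemma}\label{lemma-examples}
A finite subgroup $G\subset\gsl(V)$ has index one in each of the following cases:
\begin{enumerate}
\item $G$ has a central element of age one; for instance, $\mu_n\subset G$;
\item the dimensions of the irreducible constituents of $V$ have no common factor; for instance, $G$ preserves a line.
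\end{enumerate}
\end{lemma}

\begin{proof}
A central element $g$ of age one and order $m$ has eigenvalues $e^{2\pi ia_j/m}$, with $0\leq a_j<m$ and $\sum a_j=m$. Its eigenspaces are $G$-invariant. Let $\lambda(t)$ act on them by $t^{a_j}$. Then $\det\lambda(t)=t^m$ and $\lambda(\mu_m)=\langle g\rangle$.

In the second case write $V=\bigoplus V_j$ with $V_j$ irreducible, and choose integers $a_j$ with $\sum a_j\dim V_j=1$. Let $\lambda(t)$ act on $V_j$ by $t^{a_j}$. Then $m=1$.
\end{proof}

\begin{lemma}\label{lemma-normalise}
In Definition \ref{defn-index} we may assume that $\lambda$ is injective and has no zero weight.
\end{lemma}

\begin{proof}
Dividing the weights and $m$ by the greatest common divisor of the weights makes $\lambda$ injective. It does not change the subgroup $\lambda(\mu_m)$.

Suppose the zero weight space $V_0$ is non-zero, and let $V_1$ be the sum of the other weight spaces. Let $\nu(t)$ act by $t^{\dim V_1}$ on $V_0$ and by $t^{-\dim V_0}$ on $V_1$. Then $\lambda\nu^{mj}$ commutes with $G$, has determinant $t^m$ and agrees with $\lambda$ on $\mu_m$. Its kernel lies in $\mu_m$, so it is injective. For $j\gg0$ it has no zero weight.
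\end{proof}

\subsection{The flop at the origin}

\begin{prps}\label{prps-origin}
Let $G$ have index one. There exist a connected projective orbifold $\cZ$, a dense open substack $U_+\subset K(\cZ)$ and a derived flop $U_+\dashrightarrow U_-$ such that:
\begin{enumerate}
\item $U_-$ contains $[V/G]$ as a dense open substack;
\item the flop is an isomorphism between the complements of nowhere dense closed substacks which are proper over $\CC$;
\item $d\theta$ corresponds to a non-zero constant multiple of $\Omega$.
\end{enumerate}
\end{prps}

\begin{proof}
Take $\lambda$ as in Lemma \ref{lemma-normalise}, and write $V=V_+\oplus V_-$ according to the sign of its weights. As $m>0$, we have $V_+\neq0$. Let $H=G\cdot\lambda(\Gm)\subset\gl(V)$. The character $\det:H\to\Gm$ is surjective, and its kernel is $G\cdot\lambda(\mu_m)=G$. The eigenvalues of $g\lambda(t)$ have the form $\zeta t^a$, where $\zeta$ is an eigenvalue of $g$ and $a\neq0$. So only finitely many elements of $H$ fix a non-zero vector, and $H$ acts generically freely on $V$.

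Let $W=V\oplus\det^{-1}$, and let $p$ be the coordinate on the last summand. The $\lambda$-weights of $W$ sum to zero, so Proposition \ref{prps-linear} gives a derived flop $U_+\dashrightarrow U_-$. Since $W_0=0$, both $F_+$ and $F_-$ are proper. The open substack $\{p\neq0\}$ of $U_-$ is
\[
[(V\times H/G)/H]=[V/G].
\]

Put $\cZ^\circ=[\{v\in V: v_+\neq0\}/H]$, and let $\xi$ be the vector field of $\lambda$ on $V$. The form $\iota_\xi\Omega$ is horizontal, vanishes nowhere on $\{v_+\neq0\}$, and transforms under $H$ by $\det$. So $U_+=K(\cZ^\circ)$, with $\theta=p\,\iota_\xi\Omega$. Then
\[
d\theta=dp\wedge\iota_\xi\Omega+mp\,\Omega,
\]
and on the slice $p=1$ this is $m\Omega$. The orbifold $\cZ^\circ$ is a vector bundle over $[(V_+\setminus0)/H]$. The coarse space of the latter is a finite quotient of a weighted projective space. We take for $\cZ$ the projective completion of this vector bundle.
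\end{proof}

\begin{exmpl}
For $G=\{\pm1\}\subset\gsl_4(\CC)$ take the weights $(1,1,1,-1)$, so that $m=2$. Then $U_+$ is the total space of $\cO(-1)\oplus\cO(-2)$ over $\PP^2$. It is already a variety, and we recover the flop mentioned in the introduction.

Now let $G\subset\gsl(V')$ be any non-trivial finite subgroup, and let $V=V'\oplus V'\oplus\CC$. Every non-trivial element has age at least $2$ on $V$. So $V/G$ is singular, terminal and $\mathbb{Q}$-factorial, and has no crepant resolution. Nevertheless $G$ has index one.
\end{exmpl}

\section{Conclusion}

We can now put the three stages together.

\begin{theorem}[McKay correspondence for a compactification]\label{theorem-main}
Let $G\subset\gsl_n(\CC)$ be a finite subgroup of index one. There exist a proper orbifold $\cW$, containing $[\CC^n/G]$ as a dense open substack, and a smooth projective variety $Y$, with the following properties.
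\begin{enumerate}
\item\label{main-1} A chain of derived flops leads from $Y$ to $\cW$. In particular they are $K$-equivalent and $D(Y)\simeq D(\cW)$.
\item\label{main-2} The form $\Omega$ has no zeros on $Y$ or on $\cW$. Let $Y^\circ$ and $\cW^\circ$ be the complements of its poles. Then $D(Y^\circ)\simeq D(\cW^\circ)$, and $D^G(\CC^n)$ is a Verdier quotient of $D(Y^\circ)$.
\item\label{main-3} The finitely supported objects of $D^G(\CC^n)$, which include all $G$-constellations, embed fully faithfully into the compactly supported objects of $D(Y^\circ)$. A general free orbit is sent to the skyscraper sheaf of the corresponding point.
\item\label{main-4} For an irreducible representation $\rho$ of $G$, let $S_\rho$ be the image of $\cO_0\otimes\rho$. Then
\[
\ext^i_Y(S_\rho,S_{\rho'})=\homm_G(\rho,\ \Lambda^i\CC^n\otimes\rho').
\]
The classes $[S_\rho]$ are a basis of a direct summand of $K_0(Y)$.
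\end{enumerate}
\end{theorem}

\begin{proof}
Let $\cZ$ be as in Proposition \ref{prps-origin}. Proposition \ref{prps-canonical} gives $Y$ and a chain of derived flops from $Y$ to a proper orbifold $\cW_0\supset K(\cZ)\supset U_+$. By Proposition \ref{prps-surgery}, the flop $U_+\dashrightarrow U_-$ extends to a derived flop $\cW_0\dashrightarrow\cW$, where $\cW$ is proper and contains $[\CC^n/G]$. This proves (\ref{main-1}).

By the same two propositions, $\Omega$ has no zeros on $Y$. For each flop in the chain, condition 2 of Definition \ref{defn-flop} gives $\pi^*\divr\Omega=\pi'^*\divr\Omega$. So $\Omega$ has no zeros on any member of the chain, and the polar loci of consecutive members have the same preimage in the graph. By Lemma \ref{lemma-local}(\ref{item-restrict}) we get $D(Y^\circ)\simeq D(\cW^\circ)$, compatibly with restriction from $Y$ and $\cW$. Now $[\CC^n/G]$ is open in $\cW^\circ$, and restriction to an open substack is a Verdier quotient of bounded coherent derived categories. This proves (\ref{main-2}).

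The support of a finitely supported object on $[\CC^n/G]$ is closed in $\cW$. So extension by zero embeds these objects fully faithfully into $D(\cW)$. Their supports miss the poles of $\Omega$. Since the polar loci correspond under each flop, the supports of the matching objects of $D(Y)$ miss the poles too. These supports are therefore proper subvarieties of $Y^\circ$. On general points each flop acts as the underlying birational map. This proves (\ref{main-3}).

The formula in (\ref{main-4}) follows from (\ref{main-3}) and the Koszul resolution of $\cO_0$. Extend $\cO\otimes\rho$ to a coherent sheaf on $\cW$, and let $R_\rho$ be the matching object of $D(Y)$. Then $\chi(R_\rho,S_{\rho'})=\delta_{\rho\rho'}$, which gives the last claim.
\end{proof}

\begin{cor}\label{cor-all}
The conclusions of Theorem \ref{theorem-main} hold for:
\begin{enumerate}
\item the preimage in $\gsl_n(\CC)$ of any finite subgroup of $\pgl_n(\CC)$;
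\item any finite subgroup of $\gl_n(\CC)$, acting on $\CC^n\oplus\det^{-1}$.
\end{enumerate}
In particular, for every finite $G\subset\gsl_n(\CC)$, the stack $[\CC^n/G]\times\Aff^1$ has an orbifold compactification which is $K$-equivalent and derived equivalent to a smooth projective variety.
\end{cor}

\begin{proof}
Both kinds of group have index one by Lemma \ref{lemma-examples}.
\end{proof}

\end{document}
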